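\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}\def\Q{\mathbb{Q}}\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}
\def\AV{\mathcal{A}}\def\OO{\mathcal{O}}\def\pp{\mathfrak{p}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\Bir}{Bir}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vv}{v}

\title{Uniform Jordan property beyond rationally connected varieties}
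\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a variety of dimension $n$ in characteristic $0$, and let $\vv(X)$ be the canonical volume of the largest variety of general type dominated by $X$. We show that every finite subgroup of $\Bir(X)$ has a normal nilpotent subgroup of index at most $J(n)\vv(X)$. If the holomorphic Euler characteristic $\chi$ of $X$ is non-zero, it also has a normal abelian subgroup of index at most $J(n)\vv(X)|\chi|^{8n}$. For rationally connected varieties $\vv(X)=\chi=1$, and one recovers the theorem of Prokhorov--Shramov and Birkar.
\end{abstract}

\maketitle

\section{Introduction}

In this paper all fields have characteristic $0$, and varieties are geometrically irreducible.

By a classical theorem of Jordan, finite subgroups of $\GL_n(\C)$ have normal abelian subgroups of bounded index. Groups with this property are called \emph{Jordan}. Serre \cite{Serre} proved that the plane Cremona group is Jordan and asked about higher rank. The answer is given by the following result. It was obtained in \cite{PS16} modulo boundedness of terminal Fano varieties, which was later established in \cite{Birkar}.

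\begin{theorem}[Prokhorov--Shramov, Birkar]\label{theorem:PS}
Finite groups of birational selfmaps of rationally connected $n$-folds have normal abelian subgroups of index bounded in terms of $n$.
\end{theorem}

For other varieties the picture is more complicated. The group $\Bir(X)$ is Jordan if $X$ is not uniruled or has irregularity $q(X)=0$, see \cite{PS14}, but it is not Jordan for the product of an elliptic curve and a line \cite{Zarhin}. Guld \cite{Guld} showed that finite subgroups of $\Bir(X)$ always have nilpotent subgroups of class at most $2$ and of bounded index. In these results the bounds depend on $X$, while Theorem~\ref{theorem:PS} is uniform.

\begin{question}
Which invariants of $X$, besides its dimension, are needed to extend Theorem~\ref{theorem:PS} to all varieties?
\end{question}

The main purpose of this paper is to show that two invariants suffice. The first is $\chi(X)$, the Euler characteristic of the structure sheaf of a smooth projective model. To define the second, recall that there is a dominant rational map $X\dasharrow S$ to a variety of general type (or a point) through which all such maps factor. This is the \emph{Lang map} of \cite{Abramovich}, see Lemma~\ref{lemma:Lang}. We put $\vv(X)=\vol(K_S)$ for a smooth projective model of $S$, and $\vv(X)=1$ if $S$ is a point.

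\begin{theorem}\label{theorem:main}
For every $n$ there is a constant $J=J(n)$ with the following property. Let $X$ be any variety of dimension $n$, and let $G\subset\Bir(X)$ be a finite subgroup.
\begin{itemize}
\item[(i)] The group $G$ has a normal nilpotent subgroup of class at most $2n$ and of index at most $J\vv(X)$.
\item[(ii)] If $\chi(X)\neq0$, then $G$ has a normal abelian subgroup of index at most $J\vv(X)|\chi(X)|^{8n}$.
\end{itemize}
\end{theorem}

We say that $X$ \emph{has no quotients of general type} if $S$ is a point. This class contains rationally connected varieties and varieties of Kodaira dimension $0$, and it is closed under forming towers of fibrations. For such varieties the bound in (i) depends only on $n$. So does the bound in (ii) when $\chi(X)=\pm1$. In particular, we have the following.

\begin{corollary}
Theorem~\ref{theorem:PS} holds for all smooth projective $n$-folds $X$ without quotients of general type such that $H^i(X,\OO_X)=0$ for $i>0$.
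\end{corollary}

The proof of Theorem~\ref{theorem:main} needs a bound for torsion points of abelian varieties over function fields. For an abelian variety $\AV$ over $\C(Y)$, denote by $\Tr\AV$ its trace, that is, its largest constant abelian subvariety.

\begin{theorem}\label{theorem:torsion}
Let $Y$ be a complex variety without quotients of general type, let $\AV$ be an abelian variety over $\C(Y)$, and let $N\subset\AV(\C(Y))$ be a finite subgroup. Then the index of $N\cap\Tr\AV$ in $N$ is bounded in terms of $\dim Y$ and $\dim\AV$.
\end{theorem}

Over curves, Looper and Yap \cite{LY} bounded the torsion of traceless abelian varieties in terms of dimension and gonality; see also \cite{GG}. We follow their strategy, which goes back to Hindry and Silverman \cite{HS}. The new point is that no bound for the gonality of curves on $Y$ is required.

The linear dependence on $\vv(X)$ in Theorem~\ref{theorem:main} is optimal, because there are infinitely many simple Hurwitz groups. By \cite{Zarhin}, some hypothesis is needed in~(ii). In view of \cite{PS14} one may hope that $q(X)=0$ is enough to get a bound independent of $\chi(X)$. This is false.

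\begin{proposition}\label{proposition:example}
For every odd prime $p$ there is a complex fourfold $X$ without quotients of general type such that $q(X)=0$ and $\Bir(X)$ contains a non-abelian group of order $p^3$.
\end{proposition}

\begin{remark}
We use Birkar's theorem, but neither abundance nor any boundedness statement for Calabi--Yau varieties. Our constant $J(n)$ is not explicit, so we get nothing new about its value for rationally connected varieties. We do not claim that the numbers $2n$ and $8n$ are optimal.
\end{remark}

\smallskip
The proof goes as follows. In Section~\ref{section:preliminaries} we show that a variety that is not of general type has an equivariant fibration whose fibers are either Fano or ``almost flat''. The latter means that the canonical class is very small at the scale given by the Seshadri constant. In Section~\ref{section:abelian} we prove that a large abelian group acting on an almost flat variety produces a fibration in abelian varieties. This is the main step, and it replaces boundedness of the fibers. In Section~\ref{section:torsion} we prove Theorem~\ref{theorem:torsion}. In Section~\ref{section:Jordan} we deduce that the fiberwise part of a finite group is central up to bounded index, and conclude by induction on dimension.

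\section{Preliminaries}\label{section:preliminaries}

A variety together with a finite group of its birational selfmaps is defined over a finitely generated field, so from now on we work over~$\C$. We freely use regularization of finite groups and equivariant resolution of singularities.

A \emph{fibration} is a dominant rational map $X\dasharrow B$ with geometrically irreducible generic fiber. By \emph{its fiber} we mean the normalized closure of a very general fiber. A suitable isomorphism $\overline{\C(B)}\cong\C$ identifies it with the geometric generic fiber. We call a construction \emph{canonical} if it commutes with all isomorphisms of the data involved, including those that are not $\C$-linear. By Galois descent, a canonical fibration on the fiber comes from a factorization $X\dasharrow B'\dasharrow B$, which is equivariant for any group preserving the data.

It is convenient to prove uniform bounds by working with \emph{sequences} of varieties of fixed dimension. We omit the index of the sequence, use the symbols $O$ and $o$ with respect to it, and understand all assertions up to passing to a subsequence.

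\begin{lemma}[cf.~\cite{Abramovich}]\label{lemma:Lang}
The Lang map $X\dasharrow S$ exists. It is a canonical fibration, and its fiber has no quotients of general type.
\end{lemma}
\begin{proof}
Being of general type is inherited by generically finite covers and by subvarieties through a very general point. Also, a fibration with base and fiber of general type has total space of general type \cite{Viehweg}. So if $X$ dominates varieties $S_1$ and $S_2$ of general type, then its image in $S_1\times S_2$ is of general type. Hence $\C(X)$ has a largest subfield of general type, and this subfield is algebraically closed in $\C(X)$. The Lang map of the fiber gives a factorization $X\dasharrow S'\dasharrow S$ with $S'$ of general type, so that $S'=S$.
\end{proof}

A \emph{polarized variety} is a normal projective variety $X$ of dimension $k>0$ with an ample $\Q$-divisor $L$. Normalized subvarieties, finite covers, products, and quotients by finite groups preserving the $\Q$-linear equivalence class of $L$ get the induced polarizations. Let $\eps(X)$ be the Seshadri constant of $L$ at a very general point, and put
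\begin{gather*}
\vol(X)=L^k,\qquad \rho(X)=\vol(X)/\eps(X)^{k-1},\\
c(X)=\inf\{c\in\Q_{>0}\mid cL-K_X\sim_\Q\Delta \text{ for some Weil $\Q$-divisor }\Delta\ge0\}.
\end{gather*}
For a subvariety $V$ of dimension $d$ through a very general point $x$ one has
\begin{equation}\label{eq:Seshadri}
L^d\cdot V\ge\eps(X)^d\mult_xV,
\end{equation}
see \cite[5.1.9]{Laz}. In particular $\eps(X)^k\le\vol(X)\le\rho(X)^k$. The description of Seshadri constants by curves shows that $\eps$ does not decrease when $X$ is replaced by such a subvariety $V$, by a finite cover, or by $X\times X$.

If $X$ is not uniruled, then neither is such a $V$, and the canonical class of a resolution of $X$ is pseudo-effective \cite{BDPP}. Moreover, $\Omega_X$ is then nef on a general complete intersection curve of large degree \cite[Corollary~8.6]{Miyaoka}.

The next lemma is a version of the gap argument of Ein--K\"uchle--Lazarsfeld \cite{EKL} and Nakamaye \cite{Nakamaye}.

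\begin{lemma}\label{lemma:gap}
Let $X$ be a sequence of polarized varieties, and put $\eps=\eps(X)$. Then $X$ has a canonical fibration whose fiber $W$ has dimension $w>0$ and satisfies $\vol(W)=O(\eps^w)$. Furthermore, if $\tilde X\to X$ is a finite cover and $\tilde W$ is a component of the preimage of $W$, then
$$c(\tilde W)\le c(\tilde X)+o(1/\eps).$$
\end{lemma}
\begin{proof}
Let $k=\dim X$, and let $x$ be a very general point. Denote by $B_t(x)$ the common zero locus of all effective $D\sim_\Q L$ with $\mult_xD>t$. Let $\eps_j$ be the least $t$ such that $B_t(x)$ has codimension less than $j$ at $x$. According to Ambro and Ito \cite{AI}, one has
$$\eps_1\ge\ldots\ge\eps_k=\eps,\qquad \vol(X)\le k!\,\eps_1\cdots\eps_k.$$
We also use the differentiation lemma (\cite[Proposition~2.3]{EKL}, \cite[\S3]{AI}): if $W\ni x$ is a component of $B_t(x)$, then every effective $D\sim_\Q L$ satisfies
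\begin{equation}\label{eq:differentiation}
\mult_WD\ge\mult_xD-t.
\end{equation}

Choose $w\ge1$ so that $t=\eps_{k-w+1}$ is $O(\eps)$, while $\eps_j/\eps\to\infty$ for $j\le k-w$. If $w=k$, take $W=X$. Otherwise, let $W\ni x$ be a $w$-dimensional component of $B_t(x)$. It is a component of $B_s(x)$ whenever $t\le s<\eps_{k-w}$. For a very general $y\in W$ we get $B_t(y)\subset B_{3t}(x)$ from~\eqref{eq:differentiation}. Since $B_t(y)$ has dimension $w$ at $y$, we see that $W$ is the only component of $B_t(y)$ through $y$. Thus $W$ is the fiber of a canonical fibration, namely of the map $x\mapsto[W]$ to the Chow variety.

Choose successively divisors $D_j\sim_\Q L$, $1\le j\le k-w$, that meet properly at $x$ and satisfy $\mult_xD_j>3\eps_j/4$. Then $\mult_WD_j\ge\eps_j/2$ by~\eqref{eq:differentiation}. B\'ezout's inequality gives
$$\vol(W)\prod_{j\le k-w}(\eps_j/2)\le\vol(X)\le k!\,\eps_1\cdots\eps_k,$$
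so that $\vol(W)=O(\eps^w)$.

The divisors with multiplicity greater than $3\eps_{k-w}/4$ at $x$ cut out $W$ near its generic point. Average many general ones and multiply by the log canonical threshold at that point. We get an effective divisor $D\sim_\Q\lambda L$ with $\lambda\le2k/\eps_{k-w}=o(1/\eps)$, which is log canonical at the generic point of $W$ and has $W$ as a log canonical center.

Let $K_{\tilde X}+\Delta\sim_\Q cL$ with $\Delta\ge0$. At the generic point of $\tilde W$ the cover is \'etale and $\Delta$ is zero. Hence $\tilde W$ is a log canonical center of $\Delta$ plus the pull-back of $D$. We apply subadjunction in the form \cite[Theorem~1.1]{FH}, which needs log canonicity only at the generic point of the center. It says that on the normalization of $\tilde W$ the class $(c+\lambda)L-K_{\tilde W}$ is the sum of an effective divisor and the push-forward of a nef divisor from a birational model. This class becomes effective after adding any positive multiple of $L$, so $c(\tilde W)\le c+\lambda$.
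\end{proof}

\begin{definition}
A sequence of polarized varieties $X$ is \emph{almost flat} if they are not uniruled, $\rho(X)=O(\eps(X))$, and $c(X)\rho(X)=o(1)$.
\end{definition}

\begin{lemma}\label{lemma:structure}
Let $X$ be a sequence of varieties of positive dimension that are not of general type, and let $G\subset\Bir(X)$ be finite groups. Then, on suitable models, there are $G$-equivariant fibrations with positive-dimensional fibers $F$ of one of two kinds:
\begin{itemize}
\item $F$ is a Fano variety with terminal singularities;
\item the varieties $F$ form an almost flat sequence, with polarizations coming from $G$-invariant ones.
\end{itemize}
\end{lemma}
\begin{proof}
Assume that $X$ is smooth and projective, and that $G$ acts regularly. If $X$ is uniruled, the $G$-Minimal Model Program gives the first case, see \cite{BCHM} and \cite[\S2]{PS16}.

Otherwise, take an invariant ample class $H$ and a rational $t>0$. The divisor $K_X+tH$ is big, and has an ample model by \cite{BCHM}. Replace $X$ by this model, polarized by the image of $K_X+tH$. The group $G$ still acts, and $c(X)\le1$. The volume tends to $0$ together with $t$, so we can choose the numbers $t$ so that $\eps=\eps(X)=o(1)$. The fiber $F$ given by Lemma~\ref{lemma:gap} satisfies $\eps(F)\ge\eps$, $\rho(F)=O(\eps)$ and $c(F)=o(1/\eps)$.
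\end{proof}

Finally, we recall a theorem of Hanamura \cite[Theorems~2.1 and~2.2]{Hanamura}. A non-uniruled variety $X$ has a smooth projective model for which the reduced scheme of birational selfmaps is a group scheme. Its identity component $\Bir^0(X)$ is an abelian variety acting regularly. In particular, the general members of an irreducible family of birational selfmaps lie in one coset of $\Bir^0(X)$.

\section{Fibrations in abelian varieties}\label{section:abelian}

In this section we study a finite abelian group $A$ acting on $X$ by means of its diagonal action on $X\times X$. If $X$ is an abelian variety and $A$ is a large group of translations, then the graphs of translations have small degree in $(X\times X)/A$. We will see that such small subvarieties exist whenever $K_X$ is small, and that they force a group structure.

\begin{lemma}\label{lemma:Wronskian}
Let $X$ be a non-uniruled polarized variety of dimension $k$ with a faithful action of a finite abelian group $A$. Put $Y=X/A$, $Z=(X\times X)/A$, and $\delta=1/(20\cdot(2k)!)$. If $c(X)\rho(Y)\le\delta$, then $\eps(Z)\le2\rho(Y)/\delta$.
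\end{lemma}
\begin{proof}
Write $c=c(X)$ and $\rho=\rho(Y)$, and let $M$ be the polarization of $X\times X$. We normalize degrees on $X$ and $Y$ by $\deg D=D\cdot L^{k-1}/L^k$. Thus $0\le\deg K_X\le c$.

Suppose that $\eps(Z)>2\rho/\delta$. Let $a$ be large and divisible, and put $j=\lceil a\rho/\delta\rceil$, so that
\begin{equation}\label{eq:aj}
a+jc\le2\delta j/\rho.
\end{equation}
By \cite[5.1.17]{Laz} the space $U=H^0(X\times X,aM)^A$ separates $j$-jets at a very general point. The space of these jets has dimension $N=\binom{j+2k}{2k}\ge j^{2k}/(2k)!$.

We claim that for every $g\in A$ vanishing to order $2j$ along the graph $\Gamma_g$ imposes at most $N/2$ conditions on $U$. Since $A$ is abelian, $\Gamma_g$ is invariant and equivariantly isomorphic to $X$. Over the smooth locus its conormal bundle is $\Omega_X$. So the number of conditions is at most
$$\sum_{l<2j}h^0(Y,\mathcal G_l),$$
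where $\mathcal G_l$ is the invariant direct image of the reflexive hull of $\mathrm{Sym}^l\Omega_X(2aL)$. Miyaoka's theorem gives $\mu_{\max}(\Omega_X)\le c$, and therefore $\mu_{\max}(\mathcal G_l)\le2a+lc\le4\delta j/\rho$.

Fix $d$ such that $dL$ is very ample on $Y$. By Langer's estimate \cite[Theorem~3.3]{Langer}, a torsion-free sheaf on $Y$ of rank $r$ with $\mu_{\max}\le\mu$, where $\mu\ge0$, has at most
$$r\vol(Y)\bigl(\mu+d\log(r+1)+dk\bigr)^k$$
independent sections. The ranks of the sheaves $\mathcal G_l$ add up to at most $(2j)^k$, and $\vol(Y)\le\rho^k$. Hence for $a\to\infty$ the number of conditions is at most $((8\delta)^k+o(1))j^{2k}$. This proves the claim.

Choose an $N$-dimensional subspace of $U$ that separates $j$-jets at a general point. Its Wronskian is a non-zero section of the determinant of the bundle of $j$-jets on the smooth locus. This determinant has class $NaM+N'K_{X\times X}$ with $0\le N'\le jN$. For each $g$ the subspace has a basis in which at least half of the elements vanish to order $2j$ along $\Gamma_g$. So the Wronskian has multiplicity at least $jN/2$ along \emph{every} $\Gamma_g$.

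Restrict it to $X\times\{y\}$ for a very general $y$. We get an effective divisor of degree at most $N(a+jc)$ with multiplicity at least $jN/2$ at all points of the orbit of $y$. Pushing it to $Y$ multiplies both numbers by $|A|$. Now \eqref{eq:Seshadri} and \eqref{eq:aj} give $j/2\le\rho(a+jc)\le2\delta j$, a contradiction.
\end{proof}

\begin{proposition}\label{proposition:abelian}
Let $X$ be an almost flat sequence with faithful actions of finite abelian groups $A$ that preserve the polarizations. Suppose that $|A|\to\infty$. Then $X$ has a fibration whose fibers are birational to abelian varieties and are preserved by subgroups $A'\subset A$ with $|A'|\to\infty$.
\end{proposition}
\begin{proof}
\emph{Step 1: reduction.} Put $e=\eps(X/A)$. Since $\vol(X/A)=\vol(X)/|A|$ and $\rho(X)=O(\eps(X))$, we have $e=o(\eps(X))$ and $c(X)=o(1/e)$. Apply Lemma~\ref{lemma:gap} to $X/A$. Replace $X$ by a component of the preimage of the fiber, and $A$ by the stabilizer of this component. This is allowed because the fibration constructed below is canonical. With $k=\dim X$ and $Y=X/A$ we now have
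$$\eps(Y)\ge e,\qquad\rho(Y)=O(e),\qquad c(X)=o(1/e),\qquad\eps(X)/e\to\infty.$$

The variety $Z=(X\times X)/A$ is finite over $Y\times Y$, so $\eps(Z)\ge e$. By Lemma~\ref{lemma:Wronskian} we have $\eps(Z)=O(e)$. Apply Lemma~\ref{lemma:gap} to $Z$, and let $X\times X\dasharrow T$ be the Stein factorization of the resulting map. We call its fibers \emph{leaves}. Let $W$ be a very general leaf, let $w=\dim W$, and let $A'$ be the kernel of the action of $A$ on $T$. Then
$$\vol(W)=|A'|\cdot O(e^w),\qquad c(W)=o(1/e).$$
Since $\vol(W)\ge\eps(X)^w$, we get $|A'|\to\infty$.

\emph{Step 2: the projections $p_1,p_2\colon W\to X$ are generically finite onto their images.} Let $d$ be the dimension of a general fiber of $p_1$. This fiber has degree at least $\eps(X)^d$ by~\eqref{eq:Seshadri}. It maps birationally to its image in $Z$, because $A$ acts freely at a general point of $X$. The image of $W$ in $Y$ has degree at least $e^{w-d}$. Therefore
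$$\eps(X)^de^{w-d}\le\vol(W/A')=O(e^w),$$
so $d=0$. The same applies to $p_2$.

Let $\hat W$ be an $A'$-equivariant resolution of $W$, and put $M=p_1^*L+p_2^*L$. Call an effective $A'$-invariant divisor $D$ on $\hat W$ \emph{small} if $D\cdot M^{w-1}\le K_{\hat W}\cdot M^{w-1}$. The right hand side is at most $c(W)\vol(W)=|A'|\cdot o(e^{w-1})$. This implies the following.
\begin{itemize}
\item[$(*)$] No component of a small divisor maps onto a $(w-1)$-dimensional subvariety through a very general point of $Z$ or of $Y$.
\end{itemize}
Indeed, $A'$ would act freely at a general point of such a component. By~\eqref{eq:Seshadri} the orbit of the component would then have degree at least $|A'|e^{w-1}$.

\emph{Step 3: the varieties $p_1(W)$ are the fibers of a fibration on $X$.} Take equivariant smooth projective models $\hat X$ of $X$ and $\mathcal W$ of $X\times X$ such that the maps from $\mathcal W$ to $\hat X$ and $T$ are morphisms. Let $\hat W$ be the fiber over $t\in T$. For a general $z\in\hat W$ the differential of $p_1$ gives a surjection
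$$\phi_z\colon T_tT\to T_{p_1(z)}\hat X/dp_1(T_z\hat W)$$
onto a space of dimension $k-w$. The Pl\"ucker coordinates of $\phi_z$ are $A'$-invariant sections of $K_{\hat W}-p_1^*K_{\hat X}$. Their divisors are small, since $K_{\hat X}$ is pseudo-effective and the leaves cover $X\times X$. By~$(*)$ these divisors cannot move, so all Pl\"ucker coordinates are proportional. Thus the kernel of $\phi_z$ does not depend on $z$.

It follows that $p_1(W)$ stays constant along arcs in $T$ tangent to these kernels. So the varieties $p_1(W)$ form a family of dimension $k-w$, and only finitely many of them pass through a general point $x$. As $y$ varies in the irreducible variety $X$, the image of the leaf through $(x,y)$ is therefore constant. This gives the required fibration. Its fibers are preserved by $A'$. The same holds for $p_2$.

\emph{Step 4: the fiber $U=p_1(W)$ is birational to an abelian variety.} Put $U'=p_2(W)$, and replace $U$ and $U'$ by equivariant resolutions. The product $U\times U'$ is fibered in leaves that are generically finite over both factors. We may assume that $\hat W\to U$ is a morphism. Its ramification divisor is small, because $K_U$ is pseudo-effective. By~$(*)$ the branch divisor in $U$ does not move when the leaf varies. The same is true for $U'$.

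There are only finitely many covers with given degree and branch divisor. Hence there are finite covers $U_1\to U$ and $U_2\to U'$ such that a dense set of leaves lift to graphs of birational maps $U_1\dasharrow U_2$. In other words, the general fibers of the induced fibration on $U_1\times U_2$ are such graphs. They cover $U_1\times U_2$, and $U_1$ is not uniruled. By Hanamura's theorem we can identify both $U_1$ and $U_2$ birationally with an abelian variety $E$ so that the fibers become graphs of translations.

Let $\gamma$ be a local analytic isomorphism between open subsets of $E$ that commutes with the map $E\dasharrow U$. The tangent distribution of the fibration on $E\times E$ is pulled back from $U\times U'$, so it is preserved by $\gamma\times\mathrm{id}$. This means that $d\gamma=\mathrm{id}$, that is, $\gamma$ is a translation. Any two points of a general fiber of $E\dasharrow U$ are related by such a $\gamma$. Thus $U$ is birational to a quotient of $E$ by a finite group of translations.
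\end{proof}

\section{Torsion points}\label{section:torsion}

In this section we prove Theorem~\ref{theorem:torsion}. For an abelian variety $\AV$ of dimension $g$, the variety $\AV^\sharp=(\AV\times\AV^\vee)^4$ has a principal polarization by Zarhin's trick. Using the Baily--Borel theorem, fix a weight $\kappa=\kappa(g)$ such that Siegel modular forms of genus $8g$ and weight $\kappa$ separate points of the moduli space, and cusp forms of this weight have no common zeros on it.

Let $\AV$ be defined over the function field $K$ of a smooth projective curve. Denote by $S$ the set of places of bad reduction. The reduction is semistable over $K_1=K(\AV[3])$, and $[K_1:K]\le\nu=|\GL_{2g}(\Z/3\Z)|$. Let $h$ be the degree of the Hodge bundle over $K_1$ divided by $[K_1:K]$. Then $h>0$ if and only if $\AV$ is not isotrivial, and the corresponding number for $\AV^\sharp$ is $8h$.

The following is a variant of the determinant argument of \cite{LY}. We need it in a form that does not involve the genus of the curve.

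\begin{lemma}\label{lemma:determinant}
Given $g$ and $\sigma$, there are positive integers $b$ and $m$ with the following property. Suppose that $0<h\le\sigma|S|$. Let $\Lambda$ be the fourth power of a symmetric ample line bundle on $\AV$, and let $N\subset\AV(K)$ be a finite subgroup. Then some non-zero section of $\Lambda^m$ vanishes on $bN$.
\end{lemma}
\begin{proof}
For a place $\pp$ of $K$, let $r_\pp$ be the toric rank and $\Phi_\pp$ the component group of the N\'eron model at a place of $K_1$ over $\pp$. If $r_\pp>0$, the monodromy form $Q$ of $\AV^\sharp$ at that place has rank $8r_\pp$ and determinant $|\Phi_\pp|^8$. By its Fourier expansion, a cusp form vanishes there to order at least $\min\operatorname{tr}(RQ)$, where $R$ runs over positive definite half-integral matrices. The inequality of arithmetic and geometric means bounds this order from below by $|\Phi_\pp|^{1/g}$. Taking a cusp form that does not vanish identically on our curve, we obtain
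$$\sum_{r_\pp>0}|\Phi_\pp|^{1/g}\le8\kappa\nu h\le8\kappa\nu\sigma|S|.$$
So there is an integer $b=b(g,\sigma)$ that kills $\Phi_\pp$ for all $\pp$ in a subset $S'\subset S$ with $|S'|\ge|S|/2$.

Let $m$ be divisible by $8$, and put $V=H^0(\AV,\Lambda^m)$ and $\ell=\dim V$. Rigidify $\Lambda$ at the origin. At each place, extend scalars to the completed algebraic closure, keeping the valuation normalized on $K$. Give $\Lambda$ its canonical metric and $V$ the supremum norm. We recall the standard description of these norms.

If $r_\pp=0$, they come from the abelian scheme extending $\AV$. If $r_\pp>0$, uniformization gives a homomorphism $\mathrm{trop}$ from the points of $\AV$ to a real torus $\Pi_\R/\Pi$, which vanishes on the identity component of the N\'eron model. The monodromy pairing of $\Lambda$ makes $\Pi$ a Euclidean lattice whose non-zero vectors have squared length at least $1/\nu$. Fourier expansion of theta functions (see \cite[\S5]{BL}, \cite{FRSS}) gives an orthogonal decomposition $V=\bigoplus_{u\in\Sigma}V_u$ into spaces of equal dimension. Here $\Sigma\subset\Pi_\R/\Pi$ is a finite subgroup containing all $m$-torsion points, and every $s\in V_u$ of norm $1$ satisfies
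\begin{equation}\label{eq:theta}
-\log\|s(x)\|\ge\tfrac m2\operatorname{dist}(\mathrm{trop}(x),u)^2.
\end{equation}
The norm of $s$ is attained over $u$. Thus in all cases the supremum norm is the one defined by Moret-Bailly's integral model. His key formula (\cite[Chapter~VIII]{MB}, \cite[Theorem~I.5.1]{FC}) says that
$$\deg\det V=-\ell h/2.$$

Suppose that no non-zero section vanishes on $bN$. Then $\det(s_i(P_j))\ne0$ for a basis $s_i$ of $V$ and some $P_1,\ldots,P_\ell\in bN$. Let $a_\pp\ge0$ be $-\log$ of the norm of this determinant, computed in a basis orthonormal at $\pp$. Torsion points have canonical height $0$, so the product formula gives
\begin{equation}\label{eq:product}
\sum_\pp a_\pp=\ell h/2.
\end{equation}
We claim that $a_\pp\ge m\ell/(2^{g+6}\nu)$ for every $\pp\in S'$.

If $r_\pp>0$, then $\mathrm{trop}(P_j)=0$ for all $j$. A point $u_0\in\Sigma$ of order $2$ has distance at least $1/(2\sqrt\nu)$ from $0$. So one of any two points $u$ and $u+u_0$ has distance at least $1/(4\sqrt\nu)$ from $0$. By~\eqref{eq:theta}, at least half of the rows of our matrix have valuation at least $m/(32\nu)$, and the claim follows.

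If $r_\pp=0$, then some element of inertia acts on the special fiber $\AV_0$ by an automorphism $\gamma\neq1$, since $\pp\in S$. It preserves the reduction $\Lambda_0$ of $\Lambda$ and fixes the reductions of the points $P_j$. We have
$$\Lambda_0^4\cong(1-\gamma)^*\Lambda_0\otimes(1+\gamma)^*\Lambda_0.$$
As $\Lambda_0$ is very ample, this bundle has a non-zero section vanishing on $\ker(1-\gamma)$. Lift it to an integral section $t$. The products of $t^{m/8}$ with an orthonormal basis of $H^0(\Lambda^{m/2})$ form a part of an orthonormal basis of $V$. They give $\ell/2^g$ rows of valuation at least $m/(8\nu)$, and the claim follows again.

Now \eqref{eq:product} yields $m\le2^{g+6}\nu\sigma$. Any larger $m$ divisible by $8$ has the required property.
\end{proof}

\begin{lemma}\label{lemma:Szpiro}
Let $Y$ be a sequence of rationally connected varieties, or an almost flat sequence. Let $\AV$ be non-isotrivial abelian varieties of dimension $g$ over $\C(Y)$. Then through a general point of $Y$ there is a curve such that the restriction of $\AV$ to its normalization $C$ satisfies $0<h\le2g|S|$.
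\end{lemma}
\begin{proof}
In the first case, take a rational curve through two general points. The restriction is not isotrivial, and Arakelov's inequality \cite{Faltings}, in Deligne's form (see \cite[\S1]{LY}), gives $h\le\frac g2(|S|-2)$.

In the second case, let $C$ be a general complete intersection curve of large degree. Let $\Delta$ be the reduced divisor of bad reduction on $Y$, so that $S=C\cap\Delta$. Let $\mathcal E$ be the Hodge bundle on the cover $C_1\to C$ corresponding to $K_1$. The Gauss--Manin connection on $Y$ has logarithmic poles, so it induces a map
$$\mathcal E\to\mathcal E^\vee\otimes\Omega_Y(\log\Delta)|_{C_1}.$$
The bundle $\mathcal E$ is nef, and its subbundles killed by the Kodaira--Spencer map have non-positive degree (see \cite{Simpson}). Hence our map is non-zero on the maximal destabilizing subbundle of $\mathcal E$. Since $\mu_{\max}(\mathcal E^\vee)\le0$, we get
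$$\mu_{\max}(\mathcal E)\le\mu_{\max}\bigl(\Omega_Y(\log\Delta)|_{C_1}\bigr).$$
The bundle on the right is nef by Miyaoka's theorem, so its maximal slope does not exceed its degree. Therefore
$$h\le g\,(K_Y\cdot C+|S|).$$

Some ratio of modular forms of weight $\kappa$ gives a non-constant rational function on $Y$. Its very general level divisor $D$ satisfies $D\cdot C\le8\kappa h$. On the other hand, $D\cdot C\ge L\cdot C/\rho(Y)$ by~\eqref{eq:Seshadri}. Thus
$$K_Y\cdot C\le c(Y)\,L\cdot C\le8\kappa\,c(Y)\rho(Y)\,h=o(h),$$
and the assertion follows.
\end{proof}

\begin{lemma}\label{lemma:torsion}
Let $Y$ be as in Lemma~\ref{lemma:Szpiro}. Let $\AV$ be any abelian varieties of dimension $g$ over $\C(Y)$, and let $N\subset\AV(\C(Y))$ be finite subgroups. Then $N\cap\Tr\AV$ has bounded index in $N$.
\end{lemma}
\begin{proof}
Traces commute with products. Replacing $\AV$ by $\AV^\sharp$, we see that it is enough to treat abelian varieties with a symmetric ample line bundle of bounded degree. For these we use induction on dimension. Let $\Lambda$ be the fourth power of this bundle.

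If $\AV$ is isotrivial, it is the twist of a complex abelian variety $\AV_0$ by a finite group $\Gamma\subset\Aut(\AV_0)\subset\GL_{2g}(\Z)$, whose order is bounded. Then $N\subset\AV_0^\Gamma$. The trace is the identity component of $\AV_0^\Gamma$, and it contains $|\Gamma|N$. So the index is at most $|\Gamma|^{2g}$.

Otherwise, apply Lemma~\ref{lemma:determinant} to the curves given by Lemma~\ref{lemma:Szpiro}. They pass through a general point, so the evaluation of sections of $\Lambda^m$ on $bN$ has a kernel over $\C(Y)$ as well. Thus $bN$ lies on a divisor $D\in|\Lambda^m|$ defined over $\C(Y)$, with $b$ and $m$ bounded. Put
$$D'=\bigcap_{a\in bN}(D-a),\qquad H=\bigcap_{x\in D'}(D'-x).$$
Then $H$ is the stabilizer of $D'$. It is an algebraic subgroup defined over $\C(Y)$, and $bN\subset H\subset D$. Since $H$ is an intersection of translates of $D$, B\'ezout's inequality bounds the number and the degrees of its components. So its identity component $H^0$ is a proper abelian subvariety of bounded degree, and $N\cap H^0$ has bounded index in $N$. It remains to apply the inductive assumption to $H^0$.
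\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:torsion}}]
We consider a sequence of triples $(Y,\AV,N)$ and use induction on $\dim Y$, the case of a point being trivial. Let $Y\dasharrow B$ be given by Lemma~\ref{lemma:structure}, and let $\AV_1$ be the $\C(Y)/\C(B)$-trace of $\AV$. Its formation commutes with passing to the algebraic closure of $\C(B)$. Terminal Fano varieties are rationally connected \cite{Zhang}, so Lemma~\ref{lemma:torsion} applies to the geometric generic fiber. It shows that $N\cap\AV_1$ has bounded index in $N$. The points of $N\cap\AV_1$ are algebraic over $\C(B)$ and defined over $\C(Y)$, hence defined over $\C(B)$. Since $B$ has no quotients of general type, we conclude by induction.
\end{proof}

\section{Jordan property}\label{section:Jordan}

In this section we prove Theorem~\ref{theorem:main} and Proposition~\ref{proposition:example}. We use three facts about finite groups. An abelian subgroup of index $i$ yields a characteristic abelian subgroup of index at most $i^2$, see \cite[Theorem~1.41]{Isaacs}. A nilpotent subgroup of class at most $s$ and index $i$ yields a characteristic one of class at most $s$ and of index bounded in terms of $i$ and $s$, see \cite{KM}. Finally, a bound for the orders of abelian subgroups bounds the orders of Sylow subgroups, and hence the order of the group.

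\begin{lemma}\label{lemma:Bir0}
Let $F$ be an almost flat sequence with faithful actions of finite groups $N$ that preserve the polarizations. If $|N|\to\infty$, then $\Bir^0(F)$ is non-trivial.
\end{lemma}
\begin{proof}
The groups $N$ have abelian subgroups of unbounded order. Let $F\dasharrow B$ and $A'$ be given by Proposition~\ref{proposition:abelian}. Via the Albanese map, the generic fiber is birational to a torsor under an abelian variety $\AV$ over $\C(B)$. Finite subgroups of $\GL_{2g}(\Z)$ have bounded order, so a subgroup of bounded index in $A'$ acts by translations. Thus $\AV(\C(B))\subset\AV(\C(F))$ contains finite subgroups of unbounded order. By Lemma~\ref{lemma:torsion} the trace of $\AV$ over $\C(F)$ is non-zero. It equals the trace over $\C(B)$, because the extension $\C(F)/\C(B)$ is regular. This complex abelian variety acts faithfully on the torsor, and hence birationally on $F$.
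\end{proof}

\begin{lemma}\label{lemma:central}
Let $X$ be a sequence of varieties of positive dimension without quotients of general type, and let $G\subset\Bir(X)$ be finite groups. Then there are $G$-equivariant fibrations $X\dasharrow B$ with $\dim B<\dim X$ and with the following property. The kernel $N$ of $G\to\Bir(B)$ has a subgroup $N_0$ of bounded index that is normal in $G$ and is centralized by a subgroup of bounded index in $G$.
\end{lemma}
\begin{proof}
Start with the fibration given by Lemma~\ref{lemma:structure}, and let $F$ be its fiber.

Suppose that $F$ is a terminal Fano variety. By \cite{Birkar}, a bounded multiple of the anticanonical class of the generic fiber is very ample, and its space of sections $V$ has bounded dimension over $\C(B)$. The group $G$ acts on $V$ semilinearly, while $N$ acts linearly and faithfully. By Jordan's theorem $N$ has a characteristic abelian subgroup $N_0$ of bounded index. The group $G$ permutes the characters of $N_0$ occurring in $V$. The kernel of this permutation action has bounded index and centralizes $N_0$.

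Suppose that the sequence $F$ is almost flat. If $|N|$ is bounded, take $N_0$ trivial. Otherwise, by Lemma~\ref{lemma:Bir0} the orbits of $\Bir^0(F)$ define a canonical fibration on $F$ with positive-dimensional fibers. Changing $B$ (and $N$) accordingly, we may assume that the generic fiber of $X\dasharrow B$ is a torsor under an abelian variety $\AV$ over $\C(B)$. The group $G$ acts semilinearly on this torsor, and hence on $\AV$. Translations form a subgroup of bounded index in $N$. By Theorem~\ref{theorem:torsion} applied to $B$, the group $N_0=N\cap\Tr\AV$ has bounded index in $N$. The action of $G$ on $N_0$ by conjugation comes from its action on the complex abelian variety $\Tr\AV$. The latter factors through a finite subgroup of $\GL_{2\dim X}(\Z)$, which has bounded order.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:main}(i)}]
Assume first that $X$ has no quotients of general type. We show by induction on $n$ that $G$ has a nilpotent subgroup of class at most $2n$ and of bounded index. Suppose that there is a sequence for which the least such index tends to infinity, and apply Lemma~\ref{lemma:central} to it. By induction, $G$ has a subgroup $H$ of bounded index whose image in $\Bir(B)$ is nilpotent of class at most $2n-2$. Shrinking $H$ by a bounded index, we may assume that it centralizes both $N/N_0$ and $N_0$. Then $H$ is nilpotent of class at most $2n$, a contradiction.

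In general, let $G_0$ be the kernel of the action of $G$ on the base of the Lang map. By \cite[Theorem~1.1]{HMX}, the order of the birational automorphism group of a variety of general type is at most its canonical volume times a constant depending on the dimension. So $[G:G_0]\le C(n)\vv(X)$. The group $G_0$ acts faithfully on the fiber, which has no quotients of general type by Lemma~\ref{lemma:Lang}. Hence $G_0$ has a characteristic nilpotent subgroup of class at most $2n$ and of bounded index. This subgroup is normal in $G$.
\end{proof}

To pass from nilpotent groups to abelian ones we need fixed points. The next lemma is essentially due to Koll\'ar and Zhuang \cite{KZ}, cf.~\cite{Haution}. Let $\tau=\tau(n)$ be a common denominator of the Riemann--Roch formula in dimension $n$. Denote by $a_p$ the largest power of a prime $p$ dividing a non-zero integer $a$.

\begin{lemma}\label{lemma:fixed}
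Let an abelian $p$-group $A$ act on a smooth projective $n$-fold $Y$. Let $\xi$ be a class in the $A$-equivariant Grothendieck group of $Y$ with $\chi(\xi)\ne0$. Then some subgroup of index at most $(\tau\chi(\xi))_p$ in $A$ has a fixed point.
\end{lemma}
\begin{proof}
Realize $A$ as a Galois group over $K=\C((t_1))\ldots((t_r))$, and twist $Y$ and $\xi$ by the corresponding torsor. By Riemann--Roch the twisted variety has a zero-cycle of degree $\tau\chi(\xi)$. So it has a point over a field $K'$ with $[K':K]_p\le(\tau\chi(\xi))_p$. The image $A'\subset A$ of the absolute Galois group of $K'$ has index dividing $[K':K]$. Our point gives a point of $Y(\overline K)$ on which this Galois group acts through the action of $A'$ on $Y$. The valuation of $\overline K$ is Galois invariant and has residue field $\C$. Therefore the specialization of this point to $Y(\C)$ is fixed by $A'$.
\end{proof}

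\begin{proof}[Proof of Theorem~\textup{\ref{theorem:main}(ii)}]
Put $s=2n$ and $\chi=\chi(X)$. Let $H$ be the normal nilpotent subgroup given by~(i), and let $P$ be its Sylow $p$-subgroup. It is enough to find an abelian subgroup of index at most $\tau_p^s\chi_p^{2s}$ in $P$. Indeed, then $H$ has an abelian subgroup of index at most $\tau^s|\chi|^{4n}$, and hence a characteristic one of index at most $\tau^{2s}|\chi|^{8n}$.

Let $1=Z_0\subset\ldots\subset Z_s=P$ be a central series. Choose smooth projective models $X_i$ of $X/Z_i$ with $P$-equivariant morphisms $X_i\to X_{i+1}$. Call a class in a Grothendieck group \emph{good} if its Euler characteristic is not divisible by $p\chi_p$.

We first construct subgroups $P=P_0\supset\ldots\supset P_s$ with $[P_i:P_{i+1}]\le\chi_p$, such that $X_i$ has a good class equivariant for the image $\bar P_i$ of $P_i$ in $P/Z_i$. For $i=0$ take the structure sheaf. Given a good class on $X_i$, push it to $X_{i+1}$ and decompose it by the characters of the central subgroup $Z=\bar P_i\cap(Z_{i+1}/Z_i)$. The component of some character $\psi$ is good. Its cohomology is a virtual representation of $\bar P_i$, so there is an irreducible representation of dimension at most $\chi_p$ in which $Z$ acts by $\psi$. As $\bar P_i$ is a $p$-group, this representation is induced from a linear character of a subgroup of index at most $\chi_p$. That subgroup contains $Z$, and the character extends $\psi$. Let $P_{i+1}$ be the preimage of this subgroup, and twist the good component by the inverse character. Then $Z$ acts trivially on the resulting class, as required.

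Next we construct subgroups $P_s=Q_s\supset\ldots\supset Q_0$ with $[Q_{i+1}:Q_i]\le\tau_p\chi_p$, such that the image of $Q_i$ in $P/Z_i$ is abelian. Given $Q_{i+1}$, Lemma~\ref{lemma:fixed} provides a subgroup $Q_i$ of the required index with a fixed point on $X_{i+1}$. Diagonalizing the action at this point, we get a $Q_i$-invariant lexicographic valuation of $\C(X_{i+1})$ with residue field $\C$. For a character $\psi$ of $Z_{i+1}/Z_i$, choose a non-zero $\psi$-eigenfunction $f\in\C(X_i)$. For $g\in Q_i$ the ratio $g(f)/f$ lies in $\C(X_{i+1})$. It has valuation zero, because a power of $f$ lies in that field. Its residue defines a character of $Q_i$ that agrees with $\psi$ on $Q_i\cap Z_{i+1}$. Thus every $\psi$ kills the commutator subgroup of $Q_i$, which is therefore contained in $Z_i$.

The group $Q_0$ is abelian, and its index in $P$ is at most $\tau_p^s\chi_p^{2s}$.
\end{proof}

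We finish with the example promised in the introduction.

\begin{proof}[Proof of Proposition~\textup{\ref{proposition:example}}]
Let $K'=\C(u_1,u_2)$ and $u_3=(u_1u_2)^{-1}$. Let $K\subset K'$ be the fixed field of the involution $u_i\mapsto u_i^{-1}$. It is generated by the functions $a_i=(1-u_i)^2/u_i$, which satisfy
$$a_1a_2a_3=a_1^2+a_2^2+a_3^2-2(a_1a_2+a_2a_3+a_3a_1).$$
Hence $K=\C(x,y)$ with $x=a_1/a_3$ and $y=a_2/a_3$. In the Brauer group of $K'$ the symbols of degree $p$ satisfy
$$(x,y)=-(u_1,u_2).$$
This follows by bilinearity from the relations $(u_i,1-u_i)=0$ and $(f,1-f)=0$, where
$$f=-\frac{u_3(1-u_1)}{1-u_3},\qquad 1-f=-\frac{1-u_2}{u_2(1-u_3)}.$$

Let $E$ be an elliptic curve, and put $\Omega=\C(u_1^{1/p},u_2^{1/p})$. Identify the Galois group of $\Omega/K$ with the group $\Gamma=E[p]\rtimes\{\pm1\}$ acting on $E$. Then $F=\Omega(E)^\Gamma$ is the function field of a curve of genus one over $K$, whose Jacobian is the twist of $E$ by $K'/K$. The theta group of a line bundle of degree $p$ on $E$ acts semilinearly on a one-dimensional space over $\Omega(E)$. Therefore the field $FK'=\Omega(E)^{E[p]}$ splits $(u_1,u_2)$. Since $p$ is odd, $F$ splits $(x,y)$.

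Put $\xi=x^{1/p}$ and $\eta=y^{1/p}$. We have shown that $y$ is the norm of an element $z\in F(\xi)$. Let $X$ be a fourfold with function field $F(\xi,\eta,t)$, where $t$ is a new variable. For a primitive $p$-th root of unity $\zeta$, the $F$-automorphisms
$$(\xi,\eta,t)\mapsto(\zeta\xi,\eta,tz/\eta),\qquad(\xi,\eta,t)\mapsto(\xi,\zeta\eta,t)$$
have order $p$, and their commutator multiplies $t$ by $\zeta^{\pm1}$. So they generate a non-abelian group of order $p^3$.

The variety $X$ is ruled over a fibration in curves of genus one over the rational surface with function field $\C(\xi,\eta)$. Hence it has no quotients of general type. The extension $\C(\xi,\eta)/K$ has odd degree, so the Jacobian remains a non-trivial quadratic twist and has no non-zero homomorphisms to constant abelian varieties. Thus the Albanese map of $X$ factors through the rational surface, and $q(X)=0$.
\end{proof}

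\end{document}
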